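# Zeros of linear combinations of L-functions on and off the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that at least 67.25% of the zeros of any real linear combination of Dirichlet L-functions with a common functional equation are simple and on the critical line, whatever the number of terms. We also prove Hejhal's conjectured asymptotic formula for the number of zeros just to the right of the line. For L-functions of Dirichlet characters and holomorphic newforms, we prove the lower bound in the Bombieri–Hejhal conjecture on the number of zeros off the line.

## 1. Introduction

Let $F=\sum_{j=1}^J b_jL_j$ be a linear combination of Euler products, such as the Davenport–Heilbronn function or an Epstein zeta function.

### Zeros on the line

Montgomery conjectured that almost all zeros of $F$ lie on the critical line when $F$ has a functional equation. Bombieri and Hejhal [BH] proved this under GRH and a spacing hypothesis. Under GRH alone they obtained 34.5% for two Dirichlet L-functions.

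Unconditionally, Selberg [S2] obtained a positive proportion that tends to $0$ as $J$ grows. Dousselin [D] made it explicit, with about $2.16\cdot10^{-6}/(J\log J)$ for large $J$. For $J=2$, Lamzouri [La2] recently obtained 31%.

For a single Dirichlet L-function, the proportion
$$C_0=\tfrac32-\tfrac1{\sqrt2}\cot\tfrac1{\sqrt2}=0.67250\ldots$$
was proved in [AF], by an argument due to Claude. See [La1] for another proof and [K] for a small improvement for $\zeta$. These arguments use the Euler product, which $F$ lacks.

**Theorem 1.** Let $\chi_1,\dots,\chi_J$ be distinct primitive Dirichlet characters, let $Z_j$ be the Hardy function of $L(s,\chi_j)$, and let $b_j$ be nonzero real numbers. Then $Z=\sum b_jZ_j$ has at least $(C_0-o(1))\frac T{2\pi}\log T$ simple zeros in $[T,2T]$.

If the characters have the same conductor and parity, then $Z(t)$ is a nonvanishing multiple of $F(\frac12+it)$, where $F=\sum b_je^{i\theta_j}L(s,\chi_j)$ for suitable phases $\theta_j$. This $F$ has $\sim\frac T{2\pi}\log T$ zeros with ordinates in $[T,2T]$. So at least 67.25% of them are simple and on the line.

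### Zeros off the line

Bombieri and Hejhal conjectured that the number of zeros off the line has order $T\log T/\sqrt{\log\log T}$. Let $N_F(\sigma,T)$ count the zeros $\beta+i\gamma$ with $\beta\ge\sigma$ and $T\le\gamma\le2T$. Write $\log L_j(s)=\sum c_j(n)n^{-s}$. We consider two settings.

**(A)** Let $\mathcal P$ consist of the L-functions of primitive Dirichlet characters and of holomorphic cuspidal newforms, with critical line $\sigma=\frac12$. Each $L_j$ is a product of $\xi_j$ members of $\mathcal P$ and finitely many factors $1-\alpha p^{-s}$ with $|\alpha|\le1$. No member of $\mathcal P$ is used twice overall, and at most one $\xi_j$ is zero.

This covers the Davenport–Heilbronn function, Epstein zeta functions of negative fundamental discriminant and class number at least $2$, Hurwitz zeta functions with rational parameter of denominator at least $3$, and $\zeta(s)-a$ with $a\ne0$.

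**(B)** (Hejhal's hypotheses.) Each $L_j$ has an Euler product $\prod_p\prod_{i\le d}(1-\alpha_{j,i}(p)p^{-s})^{-1}$ with $|\alpha_{j,i}(p)|\le1$. It is meromorphic, with finitely many poles and polynomial growth in vertical strips. For some $c,C,\xi_j>0$,
$$N_{L_j}(\sigma,T)\ll T^{1-c(\sigma-1/2)}(\log T)^C,\qquad \sum_{p\le x}\frac{c_i(p)\overline{c_j(p)}}p=\xi_j1_{i=j}\log\log x+C_{ij}+O\Big(\frac1{\log x}\Big).$$

Let $\mathcal N_j$ be independent centred real Gaussians of variance $\xi_j/2$, and put $K=\frac1{4\pi}\mathbb E\max_j\mathcal N_j$. For $J=2$ this is $\sqrt{\xi_1+\xi_2}/(8\pi^{3/2})$. In that case Hejhal [He, §6] conjectured that
$$N_F\Big(\frac12+\frac1G,T\Big)\sim K\frac{TG}{\sqrt{\log G}}\tag{1.1}$$
for $(\log T)^\varepsilon\le G\le\log T/(\log\log T)^\kappa$, with $\kappa>1$. He proved the order of magnitude for almost all coefficients.

Lamzouri and Lee [LL] proved (1.1), with an error term, for all $J$ and all nonzero real coefficients. Their range is $\log\log T\le G\le(\log T)^\nu$ with $\nu\asymp1/J$; for two Dirichlet L-functions, $\nu<1/86$. Special cases with larger exponents are in [Le] and [HL].

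**Theorem 2.** Let $J\ge2$, let $b_j$ be nonzero complex numbers, and let $G=G(T)\to\infty$. Then (1.1) holds:

* in setting (A), if $G\le10^{-8}\log T/\log\log\log T$;
* in setting (B), if $G\le c\log T/\log\log T$, where $c>0$ depends on the $L_j$.

In particular, Hejhal's conjecture is true.

**Theorem 3.** In setting (A), with $J$ and $b_j$ as in Theorem 2, the lower bound in (1.1) holds whenever $G\to\infty$ and $G=o(\log T)$. Consequently $F$ has $\gg T\log T/\sqrt{\log\log T}$ zeros with $\beta>\frac12$ and $T\le\gamma\le2T$.

We do not prove Montgomery's conjecture or the upper bound in the Bombieri–Hejhal conjecture.

### Method

We use the carrier wave idea of [BH], in the probabilistic form given by Barhoumi, Hughes, Najnudel and Nikeghbali [BHNN]. Each $\log|L_j|$ behaves like a slowly varying sum of independent terms. Anti-concentration makes ties rare, so locally one term dominates.

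For Theorem 1 we show that the index of this term does not affect the pair correlation of its zeros. A related independence result for $\zeta$ is in [FGM].

For Theorems 2 and 3 we study the ties themselves, which produce the zeros off the line. This requires estimates conditional on a rare event. Section 3 gives a weighted form of Selberg's mollifier estimate [S1]; compare [AB]. Section 5 uses multiscale truncation in the spirit of [Hp, RS].

## 2. Preliminaries

Constants $c,C>0$ may change from line to line and depend on all fixed data. Fix a smooth probability density $\Phi$ supported in $(\frac12,3)$. Let $\mathbb E_T,\mathbb P_T$ refer to the measure $\Phi(t/T)\,dt/T$. Put $\eta=10^{-4}$ and $H=\eta\log T$.

The $c_j(n)$ are bounded and supported on prime powers (in (A), by Deligne and Deligne–Serre). Moreover,
$$\sum_{y<\log p\le y+h}c_i(p)\overline{c_j(p)}\,\frac{\log p}p=(\xi_j1_{i=j}+o(1))h\qquad(y\ge h\to\infty).\tag{2.1}$$
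In (A) this follows from the prime number theorem for Rankin–Selberg L-functions, and in (B) from partial summation. We work in (A) until Section 9.

Let $z_p$ be independent and uniform on the unit circle, with expectation $\mathbb E$. Extend them completely multiplicatively to $z(n)$. A *polynomial* is a finite sum
$$R=\sum_{(k,l)=1}r_{k,l}\,z(k)\overline{z(l)}.$$
Its *height* $h(R)$ is the largest $\log kl$ that occurs. Height is subadditive under products. A *weight* is a nonnegative polynomial.

Under $\mathbb E_T$ we substitute $z_p=p^{-it}$. Since $\mathbb E_T(k/l)^{-it}\ll_B(T|\log(k/l)|)^{-B}$ and $|r_{k,l}|\le\mathbb E|R|$,
$$\mathbb E_TR=\mathbb ER+O(T^{-10}\mathbb E|R|)\qquad\text{if }h(R)\le\tfrac14\log T.\tag{2.2}$$

Consider a finite sum $Y=\sum_pf_p(z_p)$ of continuous functions of mean zero. For $b,y\ge1$, call it *$(b,y)$-small* if
$$\|f_p\|_\infty\ll p^{-1/2}\min(1,b\log p/y)\quad(p\le e^y),\qquad\sum_{p>e^y}\|f_p\|_\infty^2\ll1.$$

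**Lemma 4.** Let $R$ be a weight with $h(R)\ll y$. If $Y$ is real and $(b,y)$-small, then $\mathbb E[R\,e^Y]\le\exp(Cb^{2/3})\mathbb ER$. Hence $\mathbb E[R|Y|^q]\ll_q\mathbb ER$ for complex $(1,y)$-small $Y$.

*Proof.* Normalise $\mathbb ER=1$. Let $I_0$ be the primes with $\log p>y/b$. For $k\ge1$, let $I_k$ be those with $2^{-k}y/b<\log p\le2^{1-k}y/b$. Let $Y_k$ be the corresponding part of $Y$, and put $v_k=\sum_{I_k}\|f_p\|_\infty^2$. Then $v_0\ll1+\log b$, and $v_k\ll4^{-k}$ for $k\ge1$.

The Poisson kernel of radius $3^{-1/2}$ is a contraction from $L^2$ to $L^4$ on the circle [W], and therefore on every torus. So a polynomial $Q$ of total degree at most $D$ satisfies $\|Q\|_4\le3^{D/2}\|Q\|_2$. By Hölder's inequality, $\|Q\|_2\le3^D\|Q\|_1$.

Apply this to the conditional expectation of $R$ given the variables in $I_k$, which has degree $O(b2^k)$. The Cauchy–Schwarz and Hoeffding inequalities give
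$$\mathbb E[R\,e^{qY_k}]\le\exp(Cb2^k+q^2v_k).$$
Now use Hölder's inequality for the measure $R\,dz$, with exponents $q_k=2\cdot3^k\sqrt b$:
$$\log\mathbb E[R\,e^Y]\le\sum_k(Cb2^k/q_k+q_kv_k)\ll\sqrt b\,(1+\log b).\qquad\square$$

## 3. A weighted approximation of $\log L$

Put $P_j(s)=\sum_{n\le e^H}c_j(n)n^{-s}$. Let $\mathcal B(\delta,W)$ be the set of $t$ for which the following statement fails: on the half-strip $\sigma\ge\frac12+\delta$, $|\Im s-t|\le W\delta$, every $L_j$ is zero-free and $|\log L_j-P_j|\le Ce^{-\delta H/8}$.

**Proposition 5.** Let $1\le W\le1/\delta$. For every weight $R$ with $h(R)\le H$,
$$\mathbb E_T[R1_{\mathcal B(\delta,W)}]\ll We^{-\delta H/8}\,\mathbb ER.\tag{3.1}$$
Also, with the supremum over $\sigma\ge\frac12+\frac\delta4$ and $|\Im s-t|\le C$,
$$\mathbb P_T\big(\max_j\sup\log|L_j(s)|>\lambda\big)\ll\delta^{-6}e^{-c\lambda}.\tag{3.2}$$

*Proof.* The extra Euler factors are harmless. So it suffices to treat one $L=\sum a(n)n^{-s}\in\mathcal P$, of degree $d\le2$ and conductor $q$, with truncated logarithm $P$. The estimates below are uniform under bounded shifts of $t$, which only translate $\Phi$ and rotate $R$.

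*Step 1: approximate functional equation.* Fix an even probability density $\varphi$ of Gevrey class $4/3$ supported in $[-1,1]$. Put $v(x)=\int_x^\infty\varphi$ and
$$g(w)=\int\varphi(x)e^{wx}dx\ll\exp(|\Re w|-c|w|^{3/4}).$$
Then $\frac1{2\pi i}\int_{(1)}x^{-w}g(Hw)\frac{dw}w=v(\log x/H)$.

Write the functional equation as $L(s)=\Psi(s)\overline{L(1-\bar s)}$, and put $N^2=q(t/2\pi)^d$. Let $s=\sigma+it$ with $\frac12\le\sigma\le3$. Stirling's formula gives $|\Psi(s)|\asymp N^{1-2\sigma}$ and
$$\Psi(s+w)=\Psi(s)N^{-2w}\big(1+O((1+|w|)^2/T)\big)$$
for bounded $\Re w$ and $|w|\le T^{1/10}$.

Move the line in $\frac1{2\pi i}\int_{(1)}L(s+w)N^wg(Hw)\frac{dw}w$ to $\Re w=-\sigma-\frac1{100}$. The pole of $\zeta$ contributes negligibly. Applying the functional equation and replacing $w$ by $-w$ gives
$$L(s)=A(\sigma)+\Psi(s)\overline{A(1-\sigma)}+O(T^{-1/3}),\qquad A(\sigma)=\sum_n\frac{a(n)z(n)}{n^\sigma}v\Big(\frac{\log(n/N)}H\Big).\tag{3.3}$$

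*Step 2: off-diagonal terms.* Let $B$ be $A(\sigma)$ or $N^{1-2\sigma}A(1-\sigma)$. Each has the form $\sum a(n)n^{-1/2}z(n)\omega(n,t)$, where $x^it^j\partial_x^i\partial_t^j\omega\ll1$ for $x\ge\frac12$.

Let $h(Q)\le9H$. We claim that $\mathbb E_T[QB]$ and $\mathbb E_T[Q|B|^2]$ equal their diagonal parts up to $O(T^{-1/15}\mathbb E|Q|)$. The diagonal part is obtained by first averaging over $z$ with $N$ frozen.

A term of frequency $r$ is negligible if $|\log r|\ge T^{\eta-1}$, by integration by parts. This settles $QB$. In $Q|B|^2$ the frequencies are $km/(ln)$ with $kl\le e^{9H}$. After a smooth dyadic partition, the remaining off-diagonal terms have
$$km\asymp ln\asymp X,\qquad T^{1-\eta}\ll X\ll T^{d/2+10\eta},\qquad 0<|km-ln|\ll XT^{\eta-1}.$$
There are none if $d=1$.

For $d=2$ we use Harcos [Hc, Theorem 1]. If $f$ is supported in $x,y\asymp X$ and $x^iy^jf^{(i,j)}\ll U^{i+j}$ with $U\ge1$, then for $(k,l)=1$ and $h\neq0$,
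$$\sum_{km-ln=h}a(m)\overline{a(n)}f(km,ln)\ll U^{11/10}X^{9/10+\varepsilon}.$$
Our test function contains the factor $(1+h/y)^{-it}$, so $U=T^\eta$ is admissible. Each $(k,l,h,X)$ therefore contributes $\ll T^{7\eta}X^{-1/11}\mathbb E|Q|$. There are $O(T^{30\eta})$ such quadruples, which proves the claim.

Taking $Q=1$ gives
$$\mathbb E_T|L(\sigma+it)|^2\ll\sum|a(n)|^2n^{-1/2-\sigma}\ll(\sigma-\tfrac12)^{-4}.$$
Subharmonicity and Markov's inequality now give (3.2).

*Step 3: mollifiers.* Write $1/L=\sum\mu_L(n)n^{-s}$ and put
$$M_0=\sum\mu_L(n)n^{-s}v(\log n/H-2),\qquad M_1=(M_0'+P'M_0)/H,$$
$$E_0=LM_0-1,\qquad E_1=LM_1.$$
We claim that for $\kappa\in\{0,1\}$ and $\sigma=\frac12+a$ with $a\ge1/H$,
$$\mathbb E_T[R|E_\kappa(\sigma+it)|^2]\ll e^{-aH}\mathbb ER.\tag{3.4}$$
The Dirichlet coefficients of $E_\kappa$ are $O(n^{1/4})$ and vanish for $n\le e^H$. This proves (3.4) for $\sigma\ge3$.

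For $\sigma\le3$, note that $M_\kappa\ll e^{3H}$ and $h(R|M_\kappa|^2)\le9H$. Normalise $\mathbb ER=1$. By Steps 1 and 2 it suffices to show that, in $L^2(R\,dz)$,
$$\|A(\sigma)M_\kappa-1_{\kappa=0}\|_2+\|N^{-2a}A(1-\sigma)M_\kappa\|_2\ll e^{-aH/2}.\tag{3.5}$$

Let $\mathcal L(s)$ be the Euler product of $L$ over $p\le T^2$, with $p^{-s}$ replaced by $z_pp^{-s}$. Make the same replacement in $P$. Put $\Theta_0=1$ and $\Theta_1(s)=(P'(\sigma)-\mathcal L'(s)/\mathcal L(s))/H$. Moving the Mellin integrals to the critical line gives
$$A(\sigma)=\mathcal L(\sigma)+\int\mathcal L(\tfrac12+iy)k_1(y)\,dy,\qquad N^{-2a}A(1-\sigma)=\int\mathcal L(\tfrac12+iy)k_2(y)\,dy,$$
$$M_\kappa=\frac{\Theta_\kappa(\sigma)}{\mathcal L(\sigma)}+\int\frac{\Theta_\kappa(\frac12+iy)}{\mathcal L(\frac12+iy)}k_3(y)\,dy.$$
Here $k_i(y)\ll He^{-aH}\exp(-c|Hy|^{3/4})$, because $N\ge e^{2H}$.

For $\Re s_1,\Re s_2\ge\frac12$, the function $4\log|\mathcal L(s_1)/\mathcal L(s_2)|$ is $(1+H|s_1-s_2|,H)$-small. The functions $\Theta_1(s_1)$ and $e^{aH}\Theta_1(\sigma)$ are $(1,H)$-small. By Lemma 4,
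$$\|\mathcal L(s_1)/\mathcal L(s_2)\|_4\ll\exp\big(C(H|s_1-s_2|)^{2/3}\big),\qquad\|\Theta_1(s_1)\|_4\ll1,\qquad\|\Theta_1(\sigma)\|_4\ll e^{-aH}.$$
Multiply out and use the Minkowski and Hölder inequalities. The left side of (3.5) is $\ll\exp(-aH+C(aH)^{2/3})$, as required.

*Step 4: conclusion.* We may assume $\delta H\ge8$. Put
$$I(t)=H^2\int_{\delta/2}^\infty\int_{-2W\delta}^{2W\delta}(|E_0|^2+|E_1|^2)(\tfrac12+a+it+iy)\,e^{aH/4}\,dy\,da.$$
By (3.4), $\mathbb E_T[RI]\ll We^{-\delta H/8}\mathbb ER$.

Suppose $I(t)\le1$. The mean value inequality on discs of radius $1/H$ gives $|E_\kappa(s)|\le e^{-(\sigma-1/2)H/8}$ on the half-strip. So $L\ne0$ there, and
$$(\log L-P-\log(1+E_0))'=-HE_1/(1+E_0).$$
Integrating from $+\infty$ gives $\log L-P\ll e^{-\delta H/8}$. $\square$

## 4. Proof of Theorem 1

Take $L_j=L(s,\chi_j)$ and put $\ell=\log T/2\pi$. To a nontrivial zero $\rho$ of $L_j$ attach
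$$x_\rho=\ell\big((\rho-\tfrac12)/i-t\big).$$
These points are symmetric under conjugation. We use Selberg's density theorem: the number of zeros with $|\gamma|\le4T$ and $|\beta-\frac12|\ge a$ is $\ll T^{1-ca}\log T$. See [S1, Fu]; it also follows from (3.4) and Littlewood's lemma.

### Step 1: compactness

Fix a large $A$, and let $\mathcal S$ be the square $|\Re x|,|\Im x|<A$. Put
$$f_j(x)=Z_j(t+x/\ell)\exp(-\Re P_j(\tfrac12+it)).$$
We claim that, for suitable $C_A$, with probability $1-O(e^{-cA})$ every $f_j$ lies in the compact family
$$\mathcal F_A=\{f\text{ holomorphic on }\mathcal S,\text{ real on }\mathbb R:\ |f|\le C_A,\ |f(-iA/2)|\ge1/C_A\}.$$

Put $\delta=A/\ell$ and discard $\mathcal B(\delta/2,2)$. Also discard those $t$ for which some zero has $b=|\beta-\frac12|>\delta/2$ and $|\gamma-t|\le3b$. By (3.1) and the density theorem, this costs $O(e^{-cA})$.

For the remaining $t$ and for $|\tau-t|\le\delta$, every zero satisfies $b\le\max(\delta/2,|y|)$, where $y=\gamma-\tau$. Let $\Lambda_j$ be the entire completed L-function. In the Hadamard product for $|\Lambda_j(\frac12+a+i\tau)|^2$, a symmetric pair of zeros contributes a constant times
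$$a^4+2a^2(y^2-b^2)+(b^2+y^2)^2.$$
On $|a|\le\delta$ this is largest at $a=\delta$. The same holds for the factor $a^2+y^2$ of a zero on the line. Hence $|\Lambda_j(\frac12+a+i\tau)|\le|\Lambda_j(\frac12+\delta+i\tau)|$.

By Stirling's formula, $\sup_{\mathcal S}|f_j|\ll_Ae^\Omega$ and $|f_j(-iA/2)|\gg_Ae^{-\Omega}$, where
$$\Omega=\sup_{|s-1/2-it|\le2\delta}|P_j(s)-P_j(\tfrac12+it)|.$$
By (2.2) and subharmonicity, $\mathbb E_T\Omega^2\ll_A1$. The claim follows.

### Step 2: the carrier wave

Put $V=\log\log T$ and
$$Y_j=V^{-1/2}\,\Re\sum_{p\le T^{1/V}}\chi_j(p)z_pp^{-1/2}.$$
By (2.1) and (2.2), the moments of $Y=(Y_j)$ converge to those of $J$ independent Gaussians of variance $\frac12$. Also $\Re P_j(\frac12+it)-\sqrt V\,Y_j$ has mean square $O(\log V)$.

Let $\mathcal E_j$ be the event that $Y_j$ is the largest coordinate, with ties broken arbitrarily. Outside the event of Step 1 and a further event of probability $o(1)$, we have on $\mathcal E_j$
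$$b_j^{-1}Z(t+x/\ell)\exp(-\Re P_j(\tfrac12+it))=f_j(x)+o(1)\quad\text{uniformly on }\mathcal S.\tag{4.1}$$

### Step 3: a stable local inequality

Fix a real even $\phi\in C_c^\infty(-\frac12,\frac12)$ with $\int\phi^2=1$. Put $u(x)=\int\phi(\alpha)e^{2\pi i\alpha x}d\alpha$. By Parseval's identity, $\sum_{k\in\mathbb Z}u(x-k)^2=1$ for all complex $x$.

Fix a positive integer $D<A/2$ and put $\mathbf v(x)=(u(x-k))_{k=1}^D$. For a finite conjugation-invariant multiset $\mathcal Z$ define
$$\mathsf W(\mathcal Z)=\sum_{x\in\mathcal Z}\mathbf v(x)\mathbf v(x)^{\mathsf T},\qquad\Theta(\mathcal Z)=D-\|\mathsf W-I\|^2+2(\operatorname{tr}\mathsf W-|\mathcal Z|),$$
with the Hilbert–Schmidt norm.

We use the rank–trace inequality [AF, Lemma 3.2]. Let $\mathsf P,\mathsf Q$ be Hermitian, with $\mathsf P\succeq0$ of rank at most $r$ and $\mathsf Q$ having at most $b$ positive eigenvalues. Then
$$r\ge2\operatorname{tr}\mathsf P+4\operatorname{tr}\mathsf Q-4b-\|\mathsf P+\mathsf Q\|^2.$$
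As in [AF], let $\mathsf P$ be the contribution of the $r$ simple real points of $\mathcal Z$, and let $\mathsf Q=\mathsf W-\mathsf P$. Then $\operatorname{tr}\mathsf P\le r$. Each multiple real point and each conjugate pair adds at most one positive eigenvalue, so $2b\le|\mathcal Z|-r$. Hence
$$r\ge\Theta(\mathcal Z).\tag{4.2}$$

This bound is stable. There is $\varepsilon=\varepsilon(A,D,\phi)>0$ with the following property. Let $f\in\mathcal F_A$, and let $\mathcal Z$ be its zeros in $0\le\Re x\le D$, $|\Im x|\le A/2$. If $\tilde f$ is holomorphic on $\mathcal S$, real on $\mathbb R$, and $|\tilde f-f|\le\varepsilon$, then
$$\tilde f\text{ has at least }\Theta(\mathcal Z)-3\text{ simple zeros in }(0,D).\tag{4.3}$$

Otherwise, take counterexamples with $\varepsilon_n\to0$. Along a subsequence, $f_n$ and $\tilde f_n$ tend to some $f\not\equiv0$, and $\mathcal Z_n$ tends to a multiset $\mathcal Z$ of the same size. By Hurwitz's theorem, each simple real point of $\mathcal Z$ other than $0$ and $D$ is a simple zero of $f$. It attracts exactly one zero of $\tilde f_n$, which is real by symmetry. Now (4.2) and the continuity of $\Theta$ give a contradiction.

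### Step 4: boundary terms

Let $\mathcal Z_j$ consist of the points $x_\rho$ of $L_j$ with $0\le\Re x_\rho\le D$. Outside $\mathcal B(\delta/2,2)$ they all have $|\Im x_\rho|\le A/2$. Let $\mathsf W_j$ be the matrix formed with all the nontrivial zeros of $L_j$.

Since $u(x)\ll_Be^{\pi|\Im x|}(1+|\Re x|)^{-B}$ for every $B$,
$$\|\mathsf W_j-\mathsf W(\mathcal Z_j)\|+\big|\operatorname{tr}\mathsf W(\mathcal Z_j)-|\mathcal Z_j|\big|\ll_B\Xi_j:=\sum_\rho\frac{e^{2\pi|\Im x_\rho|}}{(1+\operatorname{dist}(\Re x_\rho,\{0,D\}))^B}.$$
Take a small $a>0$ and $B=3/a$. Subadditivity of $x^a$ and the density theorem give $\mathbb E_T\Xi_j^a\ll1$, with a constant independent of $D$. So $\Xi_j\le D^{1/4}$ with probability $1-O(D^{-a/4})$.

### Step 5: pair correlation given the carrier

Put $U_{kk'}(x)=u(x-k)u(x-k')$ and $\hat U(\alpha)=\int U(x)e^{-2\pi i\alpha x}dx$. Each $\hat U_{kk'}$ is supported in $[-\lambda,\lambda]$ for some $\lambda<1$. The explicit formula gives $\mathsf W_j=\mathsf W_j^*+o(1)$ uniformly in $t$, where
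$$(\mathsf W_j^*)_{kk'}=\hat U_{kk'}(0)-\frac2{\log T}\,\Re\sum_n\frac{\Lambda(n)\chi_j(n)z(n)}{\sqrt n}\hat U_{kk'}\Big(\frac{\log n}{\log T}\Big).$$

Let $Q_j=\|\mathsf W_j^*-I\|^2$, which is a weight. By the prime number theorem,
$$\mathbb EQ_j\to\sum_{k,k'=1}^D\Big((\hat U_{kk'}(0)-1_{k=k'})^2+\int|\alpha||\hat U_{kk'}(\alpha)|^2d\alpha\Big).$$
Parseval's identity gives $\sum_{k'\in\mathbb Z}|\hat U_{kk'}|^2=\phi^2*\phi^2$. So this limit is at most $D(\mathcal C(\phi)-1)$, where
$$\mathcal C(\phi)=\int\phi^4+\iint|\alpha-\alpha'|\phi(\alpha)^2\phi(\alpha')^2\,d\alpha\,d\alpha'.$$

Let $\Pi$ be a fixed monomial in $Y$. Every frequency $k/l$ of $Q_j\Pi$ has $\min(k,l)\le T^{\lambda+o(1)}$. If $k\ne l$, then $|\log(k/l)|\ge T^{-\lambda-o(1)}$. Hence $\mathbb E_T[Q_j\Pi]=\mathbb E[Q_j\Pi]+o(1)$.

In the random model, deleting from $\mathsf W_j^*$ the powers of the primes $p\le T^{1/V}$ changes it by $o(1)$ in $L^4$. What remains is bounded in $L^4$ and independent of $Y$. Therefore
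$$\mathbb E_T[Q_j\Pi]=\mathbb EQ_j\cdot\mathbb E\Pi+o(1).$$
The method of moments, applied to the positive measure $Q_j\,d\mathbb P_T$, gives $\mathbb E_T[Q_j1_{\mathcal E_j}]=J^{-1}\mathbb EQ_j+o(1)$. Thus $Q_*=\sum_jQ_j1_{\mathcal E_j}$ satisfies
$$\mathbb E_TQ_*\le D(\mathcal C(\phi)-1)+o(1),$$
with no loss depending on $J$.

### Step 6: conclusion

Let $r(t)$ count the simple zeros of $Z$ in $(t,t+D/\ell)$. By (4.1), (4.3) and Step 4,
$$r(t)\ge D-(\sqrt{Q_*}+CD^{1/4})^2-CD^{1/4}$$
outside an event of probability $O(e^{-cA}+D^{-a/4})+o(1)$. The right side never exceeds $D$. Hence
$$D^{-1}\mathbb E_Tr\ge2-\mathcal C(\phi)-O(e^{-cA}+D^{-a/4})-o(1).$$

Choose $\Phi\le1+\varepsilon$ supported in $(1,2)$. The left side is then at most $(1+\varepsilon)/(\ell T)$ times the number of simple zeros in $[T,2T]$. Let $T$, then $A$, then $D$ tend to infinity.

Finally let $\phi^2$ approach the normalised Montgomery–Taylor window $\cos(\sqrt2\alpha)1_{|\alpha|\le1/2}$. Then $\mathcal C(\phi)\to2-C_0$, as computed in [AF]. $\square$

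## 5. Polynomial majorants for ties

Fix
$$\psi(x)=\Big(\frac{\sin x}x\Big)^2+\Big(\frac{\cos x}{x+\pi/2}\Big)^2\asymp\frac1{1+x^2}.$$
We have $\psi(x)=\int_{-2}^2\tilde\psi(u)e^{iux}du$, where $\tilde\psi$ is continuous, piecewise smooth and zero at $\pm2$.

**Lemma 6.** Let $y\ge2$ and $B,U\ge1$. Let $S=\sum_{p\le e^y}f_p(z_p)$ and $S'=\sum_{p\le e^y}g_p(z_p)$, where the summands are real trigonometric polynomials of mean zero and degree at most $B$. Suppose that
$$f_p\ll p^{-1/2},\qquad|g_p|\le Up^{-1/2},\qquad\sum_{p\le e^x}\mathbb Ef_p^2\ge c\log x-C\quad(1\le x\le y).$$

(a) For every real $x_0$ there is a weight $R\ge\psi(S-x_0)$ with $h(R)\ll By$ and $\mathbb ER\ll(\log y)^{-1/2}$.

(b) If $D$ is an integer with $D\ge CU^2$ and $CDBy\le\log T$, then
$$\mathbb E_T[\psi(S)e^{iS'}]-\mathbb E[\psi(S)e^{iS'}]\ll e^{-D}(\log y)^{-1/2}+T^{-10}.$$

*Proof.* For $0\le k\le n=\lceil\log y/\log2\rceil$, let $Y_k,Y_k'$ be the parts of $S,S'$ with $2^{k-1}<\log p\le2^k$. Let $S_r,S_r'$ be the sums over $k\le r$, with $S_{-1}=0$. The Berry–Esseen theorem gives $\mathbb E\psi(S_r-x_0)\le C_1(r+2)^{-1/2}$.

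Fix $r\le n$. Put $D_k=2D(r-k+1)$ and $X_k=uY_k+Y_k'$, and define
$$h_k(u)=\sum_{j<D_k}\frac{(iX_k)^j}{j!},\qquad Q_r=\int\tilde\psi(u)e^{-iux_0}\prod_{k\le r}h_k(u)\,du.$$
Then $h(Q_r)\le\sum_kD_kB2^k\le8DB2^r$.

Let $A_k=(1+8Y_k^2+2Y_k'^2)^{1/2}$, which bounds $|X_k|$ and $|\partial_uX_k|$. In the submultiplicative norm $\|f\|=\sum_{i\le2}\sup_{|u|\le2}|f^{(i)}|/i!$, Taylor's theorem gives
$$\|e^{iX_k}-h_k\|\le W_k^*:=\frac{(2A_k)^{D_k}}{D_k!}\le e^{6A_k-D_k},\qquad\|h_k\|\le W_k:=\sum_{j<D_k}\frac{2^jA_k^{2\lceil j/2\rceil}}{j!}\le e^{6A_k}.$$

Put $\Pi_k=W_k^*\prod_{k<l\le r}W_l$. This is a weight of height at most $8DB2^r$ that involves only the blocks $k,\dots,r$. By Hoeffding's inequality, $\mathbb Ee^{6A_k}\le e^{CU^2}$. So $\mathbb E\Pi_k\le e^{-D(r-k+1)}$ when $D\ge CU^2$.

Now use the identity
$$\prod_ke^{iX_k}-\prod_kh_k=\sum_k\Big(\prod_{l<k}e^{iX_l}\Big)(e^{iX_k}-h_k)\prod_{l>k}h_l.$$
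Integrating by parts twice in $u$ gives, with an absolute constant $C_2$,
$$|\psi(S_r-x_0)e^{iS_r'}-Q_r|\le C_2\sum_{k\le r}\psi(S_{k-1}-x_0)\Pi_k.\tag{5.1}$$

For (a), take $S'=0$ and let $D$ be a large constant. Define $R_{-1}=\psi(-x_0)$ and
$$R_r=\Re Q_r+C_2\sum_{k\le r}R_{k-1}\Pi_k.$$
By induction and (5.1), $R_r\ge\psi(S_r-x_0)$ and $h(R_r)\le16DB2^r$. Since $R_{k-1}$ and $\Pi_k$ are independent,
$$\mathbb ER_r\le C_1(r+2)^{-1/2}+2C_2\sum_{k\le r}e^{-D(r-k+1)}\mathbb ER_{k-1}.$$
Using $r+2\le(k+1)(r-k+2)$, induction gives $\mathbb ER_r\le2C_1(r+2)^{-1/2}$. Take $R=R_n$.

For (b), use (5.1) with $r=n$ and $x_0=0$. Majorise $\psi(S_{k-1})$ by the weight $R_{k-1}$ from (a). The right side is then at most a weight of height $O(DBy)$ and mean $\ll e^{-D}(\log y)^{-1/2}$. Apply (2.2) to this weight and to $Q_n$. $\square$

## 6. The zeros produced by a tie

From now on $G\to\infty$, $G=o(\log T)$, $\delta=1/G$ and $V=\log G$. Write $f[w]=f(\frac12+it+\delta w)$. Put
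$$\mathcal R_W=\{\tfrac14\le\Re w\le W,\ |\Im w|\le W\},\qquad\mathcal B_W=\mathcal B(\delta/4,4W).$$
With $B=\lfloor\min((\log T/G)^{1/4},V)\rfloor\to\infty$, define
$$X_j=\sum_{p\le e^G}\sum_{\nu\le2}c_j(p^\nu)z_p^\nu p^{-\nu/2},\qquad P_j^*(s)=\sum_{p\le e^{BG}}\sum_{\nu\le B}c_j(p^\nu)p^{-\nu s},$$
$$\Omega_W=\max_j\sup_{w\in\mathcal R_W}\big(|P_j[w]-X_j|+|P_j^*[w]-X_j|\big),\qquad\Delta=\min_{i\ne j}|\Re(X_i-X_j)|.$$
Let $\Delta^*$ be the gap between the two largest of the numbers $\Re P_j^*[1]$.

For $\Re w\ge\frac18$, each difference in $\Omega_W$ is $O(1)$ plus $1+|w|$ times a $(1,G)$-small function. Lemma 4, (2.2) and subharmonicity give, for weights with $h(R)\ll G$,
$$\mathbb E_T[R\,\Omega_W^{100}]\ll W^{102}\mathbb ER.\tag{6.1}$$

Sum Lemma 6(a) over pairs $i\ne j$ and integers $|x_0|\le\lambda+1$. For $\lambda\ge1$ this gives a weight $R_\lambda\ge1_{\Delta\le\lambda}$ with $h(R_\lambda)\ll G$ and $\mathbb ER_\lambda\ll\lambda V^{-1/2}$. Decomposing $\Omega_W$ dyadically and using (6.1), we get
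$$\mathbb P_T(\Omega_W>\lambda,\ \Delta\le3\Omega_W)\ll W^{102}\lambda^{-99}V^{-1/2}.\tag{6.2}$$

At a zero of $F$, the two largest $|b_jL_j|$ are within a factor $J$ of each other. So if $t\notin\mathcal B_W$ and $F[w]$ vanishes somewhere in $\mathcal R_W$, then
$$\Delta\le2\Omega_W+C,\qquad\Delta^*\le4\Omega_W+C.\tag{6.3}$$
For fixed $W$, the first inequality has probability $o(1)$. In particular $F\not\equiv0$.

Fix a continuous $\omega\ge0$ with compact support $\mathcal K\subset\{\Re w\ge\frac12\}$. Put $n_\omega(t)=\sum_{F[w]=0}\omega(w)$, counting multiplicities.

**Proposition 7.**
$$\lim_{M,\lambda\to\infty}\ \lim_{T\to\infty}\sqrt V\,\mathbb E_T\big[\min(n_\omega,M)1_{\Delta^*\le\lambda}\big]=K\iint\frac{\omega(w)}{(\Re w)^2}\,dA(w).$$

*Proof.* Fix $W\ge2$ with $\mathcal K$ in the interior of $\mathcal R_W$. Fix $i<j$ and put $\xi=\xi_i+\xi_j$. Define
$$x+i\theta=(P_i^*-P_j^*)[1],\qquad\Gamma_T(w)=(P_i^*-P_j^*)[w]-x-i\theta,$$
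$$u_l=V^{-1/2}\Re(P_l^*-P_i^*)[1]\quad(l\ne i,j),\qquad d\mu_T=\sqrt V\,\psi(x)\,d\mathbb P_T.$$

*Tightness.* Let $R\ge\psi(\Re(X_i-X_j))$ be given by Lemma 6(a). Then $\psi(x)\ll R(1+\Omega_W)^2$. By (6.1), $\int(1+\Omega_W)^2d\mu_T\ll1$. So $\Gamma_T$ is tight as a holomorphic function on the interior of $\mathcal R_W$.

For $\Re w\ge\frac18$, the difference $P_l[w]-P_l^*[w]$ is $o(1)$ plus $o(1)$ times a $(1,G)$-small function. Lemma 4, Proposition 5, subharmonicity and the Cauchy–Schwarz inequality therefore give $\mu_T(\mathcal B_W)\to0$ and
$$\max_l\sup_{\mathcal R_W}|\log L_l[w]-P_l^*[w]|\to0\quad\text{in }\mu_T\text{-measure}.\tag{6.4}$$

*The limit law.* In the random model, the variables $V^{-1/2}\Re P_l^*[1]$ and the values of $\Gamma_T$ are sums of independent, uniformly small terms. The covariances between these two families are $O(V^{-1/2})$.

By (2.1) and the central limit theorem, they converge to $(\mathcal N_l)$ and an independent circular Gaussian analytic function $\Gamma$ with
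$$\mathbb E\,\Gamma(w)\overline{\Gamma(w')}=\xi\int_0^\infty(e^{-wy}-e^{-y})(e^{-\bar w'y}-e^{-y})\frac{dy}y.$$
In particular $\mathbb E|\Gamma'(w)|^2=\xi/(2\Re w)^2$.

We claim that under $\mu_T$, the law of $(x,\theta\bmod2\pi,\Gamma_T,u)$ converges weakly to
$$\frac{\psi(x)\,dx}{\sqrt{\pi\xi}}\otimes\frac{d\theta}{2\pi}\otimes\operatorname{Law}(\Gamma)\otimes\operatorname{Law}\big((\mathcal N_l-\mathcal N_i)_l\mid\mathcal N_i=\mathcal N_j\big).\tag{6.5}$$

It suffices to test against $e^{i(\alpha x+k\theta+S'')}$, where $\alpha\in\mathbb R$, $k\in\mathbb Z$, and $S''$ is a real linear form in $u$ and finitely many values of $\Gamma_T$. Since $B^2G=o(\log T)$, Lemma 6(b) applies with $y=BG$ and arbitrarily large fixed $D$. The Fourier transform is therefore
$$\sqrt V\int\tilde\psi(\tau-\alpha)\,\mathbb Ee^{i(\tau x+k\theta+S'')}\,d\tau+o(1).$$

For real $f$ of mean zero with $|f|\le1$, we have
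$$|\mathbb Ee^{if}|\le\exp(-\mathbb Ef^2/3).\tag{6.6}$$
Apply this prime by prime. As $S''$ has bounded variance, the expectation in the integral is $\ll\exp(-c(\tau^2+k^2)V)$. So the limit is $0$ if $k\ne0$.

If $k=0$, replace $\tau$ by $\tau/\sqrt V$ and use dominated convergence. Fourier inversion for $\mathcal N_i-\mathcal N_j$, whose density at $0$ is $(\pi\xi)^{-1/2}$, gives the transform of (6.5). This proves the claim.

*Counting zeros.* Let $\mathcal E_{ij}$ be the event that $i,j$ index the two largest $\Re P_l^*[1]$, with ties broken arbitrarily. Along subsequences, use Skorokhod's representation for the variables in (6.4) and (6.5) together with $\Omega_W$. Almost surely no limiting $u_l$ is zero.

If some limiting $u_l$ is positive, then $\mathcal E_{ij}$ eventually fails. If all are negative, then $\mathcal E_{ij}$ eventually holds, and
$$(Fe^{-P_j^*})[w]\to b_ie^{x+i\theta+\Gamma(w)}+b_j$$
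locally uniformly. The limit is nonconstant, so $n_\omega$ converges by Hurwitz's theorem.

The zeros of the limit solve $\Gamma(w)\equiv\log(-b_j/b_i)-x-i\theta\pmod{2\pi i}$. By the area formula, their $\omega$-weighted count, integrated against $dx\,d\theta$, is $\iint\omega|\Gamma'|^2dA$.

Let $p_{ij}$ be the probability that $\mathcal N_i$ is maximal, given $\mathcal N_i=\mathcal N_j$. The function $1_{|x|\le\lambda}/\psi(x)$ is bounded. So, letting $T\to\infty$ and then $M,\lambda\to\infty$, the event $\mathcal E_{ij}$ contributes
$$\frac{p_{ij}\sqrt{\xi_i+\xi_j}}{8\pi^{3/2}}\iint\frac{\omega(w)}{(\Re w)^2}\,dA(w).$$
Gaussian integration by parts gives $\mathbb E\max\mathcal N_l=\sum_{i<j}p_{ij}\sqrt{\xi_i+\xi_j}/(2\sqrt\pi)$. Summing over pairs completes the proof. $\square$

## 7. Clusters of zeros are rare

Let $n(t)$ be the number of zeros of $F[w]$ in $\mathcal K$.

**Proposition 8.** If $G\le10^{-8}\log T/\log\log\log T$, then $\mathbb P_T(n>M)\ll M^{-2}V^{-1/2}$, uniformly for $M$ larger than a constant.

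*Proof.* The hypothesis and (3.1) give
$$\mathbb P_T(\mathcal B_W)\ll WV^{-300}.\tag{7.1}$$

*Very large $M$.* Choose $\sigma_0$ so that $|F(\sigma_0+it)|\gg1$. Jensen's formula on the disc with centre $\sigma_0+it$ and radius $\sigma_0-\frac12-\frac\delta4$ gives $n\ll G(1+\log^+\sup|F|)$. For $M>G^2$, (3.2) then yields
$$\mathbb P_T(n>M)\ll G^6e^{-cM/G}\ll M^{-3},$$
which suffices. The same argument with $\delta$ fixed gives
$$N_F(\sigma,T)\ll_\sigma T\qquad(\sigma>\tfrac12).\tag{7.2}$$

Now let $M\le G^2$. Put
$$m=\lfloor M^{1/1000}\rfloor,\qquad w_l=m^5+ilm^6\quad(1\le l\le m),\qquad r=m^{15},\qquad W=3r.$$
Let $\mathcal D\subset\mathcal R_W$ be the disc $|w-r-\frac14|\le r$. Let $P_j^\dagger$ be the part of $P_j$ with $\log p\le G/m^4$ and exponents $\nu\le2$. Then
$$P_j[w_l]-P_j^\dagger[w_l]=O(1)+m^4e^{-m}Y_{jl},\qquad\text{with }Y_{jl}\ (1,G)\text{-small}.\tag{7.3}$$

Let $\mathcal G$ be the event that, for every $l$:

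(i) $\max_j\sup_{\mathcal D}\log|L_j[w]|\le\max_j\log|L_j[w_l]|+3\sqrt M$;

(ii) $|\log L_j[w_l]-P_j^\dagger[w_l]|\le C$ for all $j$.

*Step 1: we may assume $\mathcal G$.* Suppose first that $M\le V^{10}$. By (7.1) we may discard $\mathcal B_W$. On $\{n>M\}$, (6.2) and (6.3) let us discard $\{\Omega_W>\sqrt M\}$. Then (i) holds and $\Delta\le3\sqrt M$.

Apply Lemma 4 to (7.3) with the weight $R_{3\sqrt M}$. The remaining event on which (ii) fails has probability $\ll m^9e^{-2m}\sqrt M\,V^{-1/2}$, which is acceptable.

If $M>V^{10}$, we may discard any event of probability $O(M^{-3})$. We discard:

* $\mathcal B(m^5\delta,m^2)$, by (3.1);
* the event $\max_j\sup_{\mathcal D}\log|L_j[w]|>\sqrt M$, by (3.2);
* the events $|P_j[w_l]|>\sqrt M$, since the 100th moment is $O(V^{50})$;
* the events $m^4e^{-m}|Y_{jl}|>1$, by Lemma 4.

What remains lies in $\mathcal G$.

*Step 2: many zeros force many ties.* Rescale $\mathcal D$ to the unit disc. The points of $\mathcal K$ and the points $w_l$ then satisfy $1-|z|^2\ge1/(4r)$. So the Blaschke factor of a zero in $\mathcal K$ has modulus at most $\exp(-c/r^2)$ at $w_l$.

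On $\mathcal G\cap\{n>M\}$ it follows that
$$|F[w_l]|\le e^{-cM^{0.97}}\sup_{\mathcal D}|F[w]|\le\tfrac12\max_j|b_jL_j[w_l]|.$$
Hence the two largest terms are comparable at every $w_l$. By (ii) and the pigeonhole principle, there are $i\ne j$ and a set $I$ of $k=\lceil m/J^2\rceil$ indices such that
$$S_l:=\Re(P_i^\dagger-P_j^\dagger)[w_l]=O(1)\qquad(l\in I).\tag{7.4}$$

*Step 3: many ties are unlikely.* The event (7.4) has probability at most $C^m\mathbb E_T\prod_{l\in I}\psi(S_l)$. Expand all factors but one by Fourier inversion. Apply Lemma 6(b) with $y=G/m^4$, $B=2$, $U\ll m$ and $D=\lceil Cm^2\rceil$. Up to an error $O(e^{-m^2/2}V^{-1/2})$, the probability is at most
$$C^m\int_{[-2,2]^k}\Big|\mathbb E\exp\Big(i\sum_{l\in I}u_lS_l\Big)\Big|\,du.\tag{7.5}$$

Put $\tau(x)=\sum_lu_le^{-ilm^6\delta x}$. For $G^{1/4}\le\log p\le G/m^5$, the $p$-th summand of $\sum u_lS_l$ has modulus at most $1$. Its variance is $\gg|c_i(p)-c_j(p)|^2|\tau(\log p)|^2/p$.

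We have $|\tau'|\le m^8\delta|u|$ and $m\le G^{1/500}$. Applying (2.1) on intervals of large constant length, the total variance of these summands is at least
$$c\int_{2G^{1/4}}^{G/(2m^5)}|\tau(x)|^2\frac{dx}x-o(|u|^2).$$

The range $x\le G^{1/2}$ contributes at least $cV|\tau(0)|^2-o(|u|^2)$. The function $\tau$ has period $2\pi G/m^6>G^{1/2}$ and mean square $|u|^2$. So the remaining range, which contains $\gg m$ periods, contributes $\gg|u|^2\log m$.

By (6.6), the integrand in (7.5) is at most $\exp(-cV(\sum u_l)^2-c|u|^2\log m)$. Thus (7.5) is
$$\ll C^m(\log m)^{-(k-1)/2}V^{-1/2}.$$
Summing over the at most $J^22^m$ choices of $i,j,I$ gives $O(e^{-m}V^{-1/2})$. $\square$

## 8. Proofs of Theorems 2 and 3 in setting (A)

Proposition 7 gives
$$\liminf\sqrt V\,\mathbb E_Tn_\omega\ge K\iint\omega(w)(\Re w)^{-2}dA.$$

In the range of Theorem 2, the limit exists and equals the right side. Indeed, Proposition 8 gives $\mathbb E_T(n_\omega-M)_+\ll M^{-1}V^{-1/2}$. Also, (6.2), (6.3) and (7.1) give
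$$\mathbb P_T(n_\omega>0,\ \Delta^*>\lambda)\ll(\lambda^{-99}+o(1))V^{-1/2}$$
for large $\lambda$. Let $T$, then $\lambda$, then $M$ tend to infinity.

Now take $\omega(w)=\omega_1(\Re w)\omega_2(\Im w)$ with $\int\omega_2=1$. Then
$$\mathbb E_Tn_\omega=\frac1{GT}\sum_{F(\beta+i\gamma)=0}\omega_1\big(G(\beta-\tfrac12)\big)\int\omega_2(y)\,\Phi\Big(\frac{\gamma-\delta y}T\Big)dy.$$
Approximate $1_{[1,\lambda]}$ by $\omega_1$, and $1_{[1,2]}$ by multiples of $\Phi$, from above and below. For each fixed $\lambda>1$ we obtain
$$N_F(\tfrac12+\tfrac1G,T)-N_F(\tfrac12+\tfrac\lambda G,T)\ge\big(K(1-\lambda^{-1})+o(1)\big)\frac{TG}{\sqrt{\log G}},\tag{8.1}$$
with equality in the range of Theorem 2. All our arguments apply along arbitrary sequences of admissible pairs $(T,G)$.

**Theorem 3.** Letting $\lambda\to\infty$ gives the first assertion. It follows that there is a constant $A_0$ such that, with $G=\log T/A_0$,
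$$N_F(\tfrac12+\tfrac1G,T)\ge\tfrac12KTG/\sqrt{\log G}$$
for all large $T$. Otherwise this would fail at $G=\log T_k/k$ for some $T_k\ge e^{k^2}$ and every $k$, contradicting the first assertion. $\square$

**Theorem 2.** Given $\varepsilon>0$, there is $G_0$ such that (8.1) with $\lambda=2$ is an equality up to a factor $1\pm\varepsilon$, for all admissible $G\ge G_0$ and all large $T$. Apply this to $G,G/2,G/4,\dots$ down to $G_0$, and sum. We have
$$\sum_{k:\,G/2^k\ge G_0}\frac{2^{-k-1}G}{\sqrt{\log(G/2^k)}}\sim\frac G{\sqrt{\log G}}.$$
By (7.2), the remaining zeros number $O_\varepsilon(T)$, which is negligible. $\square$

## 9. Proof of Theorem 2 in setting (B)

Only Proposition 5 needs a substitute. With $v$ and $g$ as in Section 3 and $H'=H/3$, redefine
$$P_j(s)=\sum_n\frac{c_j(n)}{n^s}v\Big(\frac{\log n}{H'}-2\Big)=\frac1{2\pi i}\int_{(1)}\log L_j(s+w)\,e^{2H'w}g(H'w)\frac{dw}w.$$
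The coefficients are bounded, equal $c_j(n)$ for $n\le e^{H/3}$, and vanish for $n>e^H$. So the moment estimates for $P_j$ in Sections 6 and 7 are unchanged.

Let $\mathcal B$ be the set of $t$ for which some $L_j$ has a zero with $\beta\ge\frac12+\frac\delta{16}$ and $|\gamma-t|\le2\log T$. The density hypothesis gives $\mathbb P_T(\mathcal B)\ll T^{-c\delta}(\log T)^C$.

Let $t\notin\mathcal B$, $\sigma\ge\frac12+\frac\delta4$ and $|\Im s-t|\le C$. Move the part $|\Im w|\le\log T$ of the contour to $\Re w=-\delta/8$. There $\log L_j\ll(\log T)^2$ by the Borel–Carathéodory theorem. The tails and horizontal segments are negligible by the decay of $g$. Hence
$$\log L_j(s)-P_j(s)\ll e^{-\delta H/24}(\log T)^C.$$
If $G\le c\log T/\log\log T$ with $c$ small, both this error and $\mathbb P_T(\mathcal B)$ are $O((\log T)^{-100})$.

Replace $\mathcal B_W$ by $\mathcal B$ throughout. Then $\mu_T(\mathcal B)\to0$ trivially, so Section 6 applies. In Step 1 of Proposition 8, the argument given for $M\le V^{10}$ now works for all $M\le G^2$.

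For $M>G^2$, note that $n\ll\log T$ always, by Jensen's formula and polynomial growth. So we may assume $M\ll\log T$ and discard $\mathcal B$. Then $n\ll G(1+\max_j\sup|P_j|)$, with the supremum over the Jensen disc of Section 7. This supremum has 100th moment $\ll G^2V^{50}$. Therefore
$$\mathbb P_T(n>M,\ t\notin\mathcal B)\ll G^2V^{50}(G/M)^{100}\ll M^{-3}.$$
The same argument with $\delta$ fixed gives (7.2). Section 8 now applies unchanged. $\square$
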